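\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\cO{\mathscr O}\def\cU{\mathscr U}\def\cS{\mathscr S}
\def\cI{\mathscr I}\def\cJ{\mathscr J}\def\cT{\mathscr T}
\def\cR{\mathscr R}\def\cZ{\mathscr Z}\def\cM{\mathscr M}
\def\bH{\mathbf H}\def\bS{\mathbf S}\def\bq{\mathbf q}
\def\fS{\mathfrak S}\def\kk{\Bbbk}
\def\GL{\mathrm{GL}}\def\GU{\mathrm{GU}}\def\St{\mathrm{St}}
\def\Pol{\mathrm{Pol}}\def\ch{\operatorname{ch}}\def\tr{\operatorname{tr}}
\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}
\def\Desc{\operatorname{Desc}}

\title{Row and column removal for finite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
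\begin{abstract}
We prove that the unipotent decomposition numbers of $\GU_n(q)$ obey James's row and column removal rules, for all $q$ and all primes $\ell\nmid q$. This was predicted by Dudas and Malle. Using the affine Hecke algebra which acts on powers of Harish-Chandra induction, we first show that the highest derivative of a simple unipotent module of a finite classical group is simple. We deduce the column rule. The row rule comes from a parallel argument for Lusztig induction, carried out on Soergel bimodules.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $G_n=\GU_n(q)$ and let $\ell$ be a prime not dividing $q$. The unipotent characters $\chi_\lambda$ of $G_n$ and its simple unipotent modules $D_\lambda$ in characteristic $\ell$ are both labelled by the partitions of $n$. The multiplicities $d_{\lambda\mu}$ of $D_\mu$ in the reduction of $\chi_\lambda$ are unknown in general. For $\GL_n(q)$, James \cite[Rule 5.8]{J} showed that the corresponding numbers are unchanged by two operations:
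\begin{itemize}
\item[(a)] deleting the first columns of $\lambda$ and $\mu$, when they have equal length,
\item[(b)] deleting the first rows of $\lambda$ and $\mu$, when they have equal length.
\end{itemize}

Dudas and Malle computed the unipotent decomposition matrices of the unitary groups for $n\leqslant10$, up to a few entries. They found that both rules hold in their tables \cite[Prop.~6.7]{DM} and predicted that they hold for all $n$. When $-q$ has even order modulo $\ell$, the work of Gruber and Hiss \cite{GrH} reduces the question to $q$-Schur algebras. No such reduction is available when this order is odd, and some of James's other rules then fail \cite{DM}. Later work gives the decomposition numbers in certain Harish-Chandra series of types B, C, D \cite{DN}, and controls their dependence on $q$ in a fixed rank \cite{E3}. To our knowledge both rules have remained open. Our purpose is to prove them, with no condition on $q$ or $\ell$, see Theorems \ref{thm:col} and \ref{thm:row}.

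The starting point is an idea of Dudas, Varagnolo and Vasserot \cite{DVV}, which extends that of Chuang and Rouquier \cite{CR}. One studies natural transformations of Harish-Chandra induction instead of endomorphisms of individual induced modules, and finds that they form an affine Hecke algebra of type A. In \cite{DVV} this yields branching rules and derived equivalences. We apply it to the \emph{derivatives} of a module, that is, the Whittaker vectors in its Harish-Chandra restrictions. We show that an affine Schur algebra accounts for all the operators by which the group acts on a derivative. On the highest nonzero derivative only symmetric polynomials survive, and these act by scalars. Hence the highest derivative of a simple unipotent module is simple, see Theorem \ref{thm:der}. This holds for unitary, symplectic and orthogonal groups. It is an analogue of a theorem of Zelevinsky \cite{Z1} for $p$-adic $\GL_n$.

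For unitary groups the highest derivative deletes two columns at once. An exact functor built from the Weil representation deletes a single column, but gives only an inequality. Two such inequalities compose to the equality for two columns, so each is an equality. This proves (a).

For (b), a very long first row can be deleted by the Howe correspondence in the stable range. It remains to lengthen the first row by one box, which is done by Lusztig induction from $G_n\times G_1$. Here we again show that, modulo an ideal, all morphisms between induced objects come from the smaller group. We do this on Soergel bimodules, using Eteve's description of the unipotent blocks as a trace \cite{E1,E2,E3}. These preprints are used only in Section \ref{sec:row}, and the column rule does not depend on them. We do not treat row removal in types B, C, D.

Section \ref{sec:schur} contains the spanning result for affine Schur algebras. Section \ref{sec:unip} collects what we need on unipotent representations. Highest derivatives are studied in Section \ref{sec:der}. The two rules are proved in Sections \ref{sec:col} and \ref{sec:row}.

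\section{Affine Schur algebras}\label{sec:schur}

In this section $\cO$ is a domain of characteristic zero, $Q$ is a prime power invertible in $\cO$, and $t=Q^{-1}$. The polynomial representation used below is standard, see \cite{MS}.

\subsection{Definitions}
Let $\sigma_i=(i,i+1)\in\fS_m$. Let $\bH_m$ be the $\cO$-algebra generated by $T_1,\dots,T_{m-1}$ and commuting elements $X_1,\dots,X_m$, subject to the braid relations and
$$(T_i+1)(T_i-t)=0,\qquad T_iX_{i+1}T_i=tX_i,\qquad T_iX_j=X_jT_i\quad(j\neq i,i+1).$$
It has the basis $(T_w)_{w\in\fS_m}$ over $\Pol=\cO[X_1,\dots,X_m]$. It embeds in $\operatorname{Frac}(\Pol)\rtimes\fS_m$ by
$$T_i=t+\alpha_{i,i+1}(\sigma_i-1),\qquad \alpha_{ij}=\frac{X_i-tX_j}{X_i-X_j},$$
and so acts on $\Pol$. In this embedding,
\begin{equation}\label{eq:lead}
T_w=\Big(\prod_{i<j,\ w^{-1}(i)>w^{-1}(j)}\alpha_{ij}\Big)\,w+\text{terms of smaller length}.
\end{equation}

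For a composition $\kappa$ of $m$, let $\fS_\kappa$ be the Young subgroup and $w_\kappa$ its longest element. Set $\Pol^\kappa=\Pol^{\fS_\kappa}$ and $y_\kappa=\sum_{w\in\fS_\kappa}T_w$. Then $y_\kappa^2=[\kappa]y_\kappa$ with $[\kappa]=\sum_{w\in\fS_\kappa}t^{l(w)}\neq0$. Moreover $y_\kappa=(\sum_{w\in\fS_\kappa}w)\,\Pi_\kappa$, where $\Pi_\kappa$ is the product of the $\alpha_{ji}$ over the pairs $i<j$ in a common block. We set
$$\bS(\kappa,\nu)=\{a\in\bH_m\mid T_ia=ta\text{ for }\sigma_i\in\fS_\kappa,\ aT_j=ta\text{ for }\sigma_j\in\fS_\nu\}.$$
This is $y_\kappa\bH_m\cap\bH_my_\nu$. The product of $a\in\bS(\kappa,\nu)$ and $a'\in\bS(\nu,\nu')$ is $a*a'=aa'/[\nu]$.

Each $a\in\bS(\kappa,\nu)$ has the form $\sum_wf_w\,w\,\Pi_\nu$, with $f_{uwu'}=u(f_w)$ for $u\in\fS_\kappa$ and $u'\in\fS_\nu$. We identify $a$ with the operator
$$a/[\nu]=\sum_{w\in\fS_m/\fS_\nu}f_w\,w\ :\ \Pol^\nu\longrightarrow\Pol^\kappa,$$
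which determines the $f_w$. The product $*$ becomes composition. If $\nu$ refines $\kappa$, then $y_\kappa\in\bS(\nu,\kappa)$ is the inclusion, and $y_\kappa\in\bS(\kappa,\nu)$ is the \emph{merge} $g\mapsto\sum_{w\in\fS_\kappa/\fS_\nu}w(g\,\Pi_\kappa/\Pi_\nu)$.

\subsection{Compositions with two parts}

\begin{proposition}\label{prop:span}
Let $\kappa=(c,r)$ with $0\leqslant r\leqslant c$, and put $\kappa_s=(c+s,r-s)$. Then
$$\bS(\kappa,\kappa)=\Pol^\kappa y_\kappa+\sum_{s=1}^r\bS(\kappa,\kappa_s)*\bS(\kappa_s,\kappa).$$
\end{proposition}

\begin{proof}
Index the coset $w\fS_\kappa$ by the set $J=w([c+1,m])$. The double cosets are indexed by $|J\cap[1,c]|$. Let $0\neq a\in\bS(\kappa,\kappa)$, and let $s$ be the largest value of $|J\cap[1,c]|$ for which $f_J\neq0$. We argue by induction on $s$. Put
$$J_1=[1,s],\quad I_1=[s+1,c],\quad J_2=[c+1,m-s],\quad I_2=[m-s+1,m],$$
and write $\alpha(A,B)=\prod_{i\in A,j\in B}\alpha_{ij}$. The longest element $w$ of the $s$-th double coset has $J=J_1\cup J_2$, and it is the longest element in the support of $a$. Let $p\in\Pol$ be the coefficient of $T_w$ in $a$. By \eqref{eq:lead},
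$$f_J=p\cdot\alpha(J_1,I_1\cup I_2)\,\alpha(J_2,I_2).$$
As $f_J$ is fixed by the stabilizer of $J$ in $\fS_\kappa$, the polynomial $p$ is symmetric in each of $J_1,I_1,J_2,I_2$. If $s=0$, then $a=py_\kappa$ and we are done.

Suppose that $s>0$. Put $\nu=(c,s,r-s)$ and take $h,h'\in\Pol^\nu$. Consider the composite
$$\Pol^\kappa\subset\Pol^\nu\xrightarrow{h}\Pol^\nu\xrightarrow{\rm merge}\Pol^{\kappa_s}\subset\Pol^\nu\xrightarrow{h'}\Pol^\nu\xrightarrow{\rm merge}\Pol^\kappa.$$
Its terms are indexed by $s$-element sets $B\subset[c+1,m]$ and $A\subset[1,c]\cup B$. The pair $(A,B)$ contributes to the coset $A\cup([c+1,m]\setminus B)$. So only the double cosets of index at most $s$ occur, and only $(A,B)=(J_1,I_2)$ contributes to $J$. Its coefficient is
$$h'(J_1\cup I_1;I_2;J_2)\ h(I_1\cup I_2;J_1;J_2)\cdot\alpha(J_1,I_1\cup I_2)\,\alpha(J_2,I_2).$$
The symmetric polynomials in $I_1$ lie in the ring generated by those in $I_2$ and those in $I_1\cup I_2$. Hence $p$ is a sum of such products $h'h$. Subtracting the corresponding composites from $a$ lowers $s$.
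\end{proof}

\section{Unipotent representations}\label{sec:unip}

We now fix notation for the finite groups and record two character identities. Our reference for Deligne--Lusztig theory is \cite{DiM}.

\subsection{Basics}
Let $q$ be a power of a prime $p\neq\ell$. Let $(K,\cO,\kk)$ be an $\ell$-modular system which splits all the groups involved. For a subgroup $S$ we write $e_S=|S|^{-1}\sum_{g\in S}g$. The composition factors of a character $\chi$ are those of its reduction, and $d(\chi,D)$ is the multiplicity of $D$. A simple module is \emph{unipotent} if it is a composition factor of a unipotent character.

In $\GL_m=\GL_m(Q)$, let $\mathsf B_m$ and $N_m$ be the groups of upper triangular and unitriangular matrices. Fix a regular character of $N_m$. For a composition $\kappa$, keep its values on the simple root subgroups inside the blocks of $\kappa$ and make it trivial on the others. Let $\gamma_\kappa\in\cO N_m$ be the idempotent of this character. Thus $\gamma_m$ generates the Gelfand--Graev module $\Gamma_m$. The Harish-Chandra restriction of a Gelfand--Graev character is a Gelfand--Graev character. The same then holds over $\cO$, because these modules are projective.

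\subsection{Steinberg lattices}
Put $b^0=e_{\mathsf B_m}$. The lattice $\cO\GL_m\,b^0$ is the permutation module on $\GL_m/\mathsf B_m$. The elements $T_i=-b^0\sigma_ib^0$ act on it on the right and satisfy the relations of Section \ref{sec:schur}. Set
$$\St_\kappa=\{x\in\cO\GL_m\,b^0\mid xT_i=tx\text{ for }\sigma_i\in\fS_\kappa\}.$$
This lattice is induced from the Steinberg lattice of the Levi subgroup of type $\kappa$. It contains $y_\kappa$ and the Whittaker vector $u^0_\kappa=\gamma_\kappa w_\kappa b^0$. The next lemma is known, compare \cite[\S3]{BDK}.

\begin{lemma}\label{lem:st}
The vector $u^0_\kappa$ generates $\St_\kappa$.
\end{lemma}

\begin{proof}
We may take $\kappa=(m)$ and use induction on $m$. We must show that $u_m^0$ has nonzero image in every simple quotient $D$ of $\St_m$. If $D$ is cuspidal this holds, since cuspidal modules of $\GL_m$ have Whittaker vectors and $\gamma_m\St_m=\cO u_m^0$. Otherwise $D$ embeds in a module induced from a simple module $D'$ of a proper standard Levi subgroup $L\subset P$. The Harish-Chandra restriction of $\St_m$ is the Steinberg lattice of $L$, the projection being restriction of functions to $P/\mathsf B_m$. By adjunction this lattice maps onto $D'$, and by induction its Whittaker vector has nonzero image. Up to a unit, that vector is the restriction of a translate of $u^0_m$, namely to the fibre over a point of the open cell of $\GL_m/P$.
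\end{proof}

Let $\varepsilon^0\in K\GL_m$ be the central idempotent of the unipotent characters. The unipotent part of $K\GL_m\gamma_\kappa$ has the character of $\St_\kappa$. So right multiplication by $u_\kappa^0$ is an isomorphism $K\GL_m\gamma_\kappa\varepsilon^0\to K\St_\kappa$. Its inverse gives an element $\bar u_\kappa\in b^0K\GL_m$ with
\begin{equation}\label{eq:ubar}
u^0_\kappa\,\bar u_\kappa=\gamma_\kappa\varepsilon^0 .
\end{equation}

\subsection{Unitary groups}
We treat $\GL_n(q)$ and $G_n=\GU_n(q)$ together, with $\bq=q$ for the first and $\bq=-q$ for the second. The maximal torus $\mathsf T_\rho$ of type $\rho\vdash n$ has order $|\prod_i(\bq^{\rho_i}-1)|$. Let $\ch$ be the linear map from symmetric functions to class functions with $\ch(p_\rho)=R_{\mathsf T_\rho}(1)$. It takes products to Lusztig induction, which we denote by $\circ$. By \cite{LS}, $\ch(s_\lambda)=\pm\chi_\lambda$, and $\ch(s_n)=1_n$ is the trivial character. We write $f^\perp$ for the adjoint of multiplication by $f$, and $\geqslant$ for the dominance order.

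\begin{theorem}[Geck \cite{G}]
The simple unipotent $\kk G_n$-modules have a labelling $(D_\mu)_{\mu\vdash n}$ such that $d_{\lambda\mu}=d(\chi_\lambda,D_\mu)$ is $1$ if $\mu=\lambda$ and $0$ unless $\mu\geqslant\lambda$.\qed
\end{theorem}

Define $\omega(g)=\bq^{\dim\ker(g-1)}$ and
$$\widetilde\Gamma_k=\sum_{\rho\vdash k}z_\rho^{-1}\operatorname{sgn}(\rho)\prod_i(\bq^{\rho_i}-1)\,R_{\mathsf T_\rho}(\delta_1),$$
where $\delta_\tau$ is the characteristic function of $\tau\in\mathsf T_\rho$. This is the Gelfand--Graev character for $\GL_k(q)$, and is that character up to sign for $G_k$. The second identity below is due to Srinivasan \cite{S} for large $q$.

\begin{lemma}\label{lem:id}
For $f$ of degree $n$, $g\in G_n$ and $h\in G_m$ we have
\begin{align}
\omega\cdot\ch(f)&=\sum_k\widetilde\Gamma_k\circ\ch(s_{1^k}^\perp f),\label{eq:I}\\
\omega(g\otimes h)&=\sum_k(-1)^k\sum_{\pi\in\operatorname{Irr}G_k}(\pi\circ1_{n-k})(g)\,(\pi\circ1_{m-k})(h).\label{eq:II}
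\end{align}
\end{lemma}

\begin{proof}
Consider first the general linear groups, omitting the sign in \eqref{eq:II}. Then $\omega$ is the permutation character on vectors. So $\omega\chi$ is the sum of $\chi$ and the character induced from its restriction to the mirabolic subgroup. The decomposition of this restriction into derivatives \cite[\S13]{Z2} gives \eqref{eq:I}. Sorting tensors by rank gives \eqref{eq:II}.

In both families all class functions are uniform. Hence the $k$-th term of \eqref{eq:II}, including its sign in the unitary case, is
$$\sum_{\rho\vdash k}z_\rho^{-1}\prod_i(\bq^{\rho_i}-1)\sum_{\tau\in\mathsf T_\rho}(R_{\mathsf T_\rho}(\delta_\tau)\circ1_{n-k})(g)\,(R_{\mathsf T_\rho}(\delta_{\tau^{-1}})\circ1_{m-k})(h).$$
The eigenvalues of $g$ and $h^{-1}$ form orbits under $\zeta\mapsto\zeta^{\bq}$. The \emph{type} of $(g,h)$ records the size $d$ of each orbit, the two Jordan partitions attached to it, and which orbit is $\{1\}$. Evaluate the two identities by the character formula. We get sums over the assignments of the parts of the torus types to these orbits. Each part contributes a factor $d$, and each orbit contributes Green polynomials in $\bq^d$. By Ennola duality \cite{K}, these are the same polynomials for both families. So for a fixed type each identity is a polynomial identity in $\bq$. It holds for all large prime powers, hence also for $\bq=-q$.
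\end{proof}

For every $q$, the Weil representation of $G_n$ has character $(-1)^n\omega$, see \cite{Ge}. Let $\Omega_{n,m}$ be a lattice in the Weil representation of $G_{nm}$, stable under the Heisenberg group and restricted to $G_n\times G_m$. Put $\Omega_n=\Omega_{n,1}$, viewed as an $\cO G_n$-module.

\section{Highest derivatives}\label{sec:der}

In this section $G$ is the isometry group of a nondegenerate hermitian, symplectic or quadratic space $V$ over $\mathbb F_Q$, where $Q=q^2$ in the hermitian case and $Q=q$ otherwise. For orthogonal groups, isotropic means totally singular, and the unipotent characters are those lying over unipotent characters of the identity component.

\subsection{Derivatives}
Fix a maximal family of hyperbolic pairs $v_i,v_i^*$. Let $G^{[m]}$ be the isometry group of the span of the first $m$ pairs, and $G^{(m)}$ that of its orthogonal complement. The stabilizer $P_m$ of $Y_m=\langle v_1,\dots,v_m\rangle$ has unipotent radical $U_m$ and Levi complement $\GL_m\times G^{(m)}$. For a composition $\kappa$ of $m$ put $e_\kappa=e_{U_m}\gamma_\kappa$. The \emph{$m$-th derivative} of a $G$-module $M$ is the $G^{(m)}$-module $e_mM$. It is exact in $M$.

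Let $\varepsilon\in KG$ be the central idempotent of the unipotent characters, and put $\cU=\cO G\varepsilon$. Unipotent lattices and simple unipotent modules are $\cU$-modules. Harish-Chandra restriction preserves unipotence, so $\varepsilon e_{U_m}=\varepsilon e_{U_m}\varepsilon^0$.

\subsection{The action of the affine Hecke algebra}
Put $b=e_{U_m}b^0$. Let $\tau_j\in G^{[m]}$ exchange $v_j$ and $v_j^*$ up to sign and fix the other pairs. The $\sigma_i$ and $\tau_m$ lift the Coxeter generators of the Weyl group $W_m$ of type $B_m$. Following \cite[\S4.2, \S6.2]{DVV}, with a different normalization, we set
$$T_i=-b\sigma_ib,\qquad X_j=Q^{-j}\,b\tau_jb.$$
If $l(ww')=l(w)+l(w')$, then $bwbw'b=bww'b$. Indeed, every positive root subgroup is conjugated into $\mathsf B_mU_m$ by $w$ or by $w'^{-1}$. This gives the braid relations of type $B_m$ and the relation $T_iX_{i+1}T_i=tX_i$. We obtain a homomorphism $\bH_m\to bKGb$.

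Each $bwb$ is a unit multiple of a double coset operator on the permutation lattice $\cO G\,b$. Therefore $\bH_m$ preserves this lattice, even if $\ell$ divides $Q-1$. Let $\mathfrak h$ be the $\cO$-span of the elements $bwb$ with $w\in W_m$. They are linearly independent and lift to $\bH_m$ through reduced expressions. We use this to regard $\mathfrak h$ as a submodule of $\bH_m$. It is stable under the $T_i$ on both sides.

Put $u_\kappa=e_{U_m}u^0_\kappa$. Let $a=y_\kappa h\in\bS(\kappa,\nu)$. The element $u_\kappa h=u_\kappa a/[\kappa]$ lies in $e_\kappa\cO G\,b$, and right multiplication by $T_j$ multiplies it by $t$ when $\sigma_j\in\fS_\nu$. By Lemma \ref{lem:st}, induced up to $G$, there is $\xi\in e_\kappa\cO Ge_\nu$ such that
\begin{equation}\label{eq:phi}
\xi\,u_\nu=u_\kappa\,a/[\kappa].
\end{equation}
By \eqref{eq:ubar}, the element $\phi(a)=\varepsilon\xi$ depends only on $a$. We obtain linear maps
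$$\phi:\bS(\kappa,\nu)\longrightarrow e_\kappa\cU e_\nu,\qquad\phi(a*a')=\phi(a)\phi(a').$$
Set $\cZ_c=\phi(\Pol^{(c)}y_c)$. This is a commutative subalgebra of $e_c\cU e_c$. It centralizes $G^{(c)}$, because $u_c$ and the image of $\bH_c$ do.

\begin{lemma}\label{lem:onto}
If $\xi\in e_\kappa\,\cO G^{[m]}\,e_\nu$, then $\varepsilon\xi\in\phi(\bS(\kappa,\nu))$.
\end{lemma}

\begin{proof}
Let $\cM=e_{U_m}\cO G^{[m]}\,b$. By the Bruhat decomposition of $G^{[m]}$, it is generated over $\GL_m$ by the elements $e_{U_m}db=bdb$, with $d$ minimal in $\fS_md\subset W_m$. Hence $K\cM$ is a unipotent $\GL_m$-module. Also $bK\cM=K\mathfrak h$ and $\cM\cap K\mathfrak h=\mathfrak h$.

Now $\xi u_\nu\in\gamma_\kappa\cM$, so \eqref{eq:ubar} gives $\xi u_\nu=u_\kappa h$ with $h\in K\mathfrak h$. By Lemma \ref{lem:st} there is $\theta\in\cO\GL_m$ with $\theta u_\kappa=y_\kappa$. The element $a=\theta\xi u_\nu=y_\kappa h$ lies in $\cM\cap K\mathfrak h=\mathfrak h$. The two expressions for $a$ show that $a\in\bS(\kappa,\nu)$. It satisfies \eqref{eq:phi}.
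\end{proof}

\subsection{The operators on a derivative}
Fix $c$ and write $G'=G^{(c)}$.

\begin{lemma}\label{lem:cosets}
We have $e_c\cO Ge_c=\sum_r\cO G'\cdot e_{(c,r)}\,\cO G^{[c+r]}\,e_{(c,r)}\cdot\cO G'$, where $0\leqslant r\leqslant c$ and $c+r$ is at most the Witt index.
\end{lemma}

\begin{proof}
By Witt's theorem, each double coset of $P_c$ contains an element $w\in G^{[c+r]}$ of the following form. It fixes $v_1,\dots,v_{c_0}$. It exchanges the next $r$ vectors, which span a space $Y$, with $v_{c+1},\dots,v_{c+r}$, which span a space $Y'$. It acts as $\tau_j$ on the pairs with $c_0+r<j\leqslant c$.

Let $N\subset\GL_c$ be the standard unipotent radical of type $(c_0,r,c-c_0-r)$. Let $U'$ be the unipotent radical of the stabilizer of $Y'$ in $G'$. Both $w$ and $w^{-1}$ conjugate $N$ and $U'$ into $U_c$. So $z=e_{U_c}we_{U_c}$ absorbs $e_N$ and $e_{U'}$ on either side, and the double coset contributes
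$$\cO G'\cdot(\gamma_c\,\cO\GL_c\,e_N)\,z\,(e_N\,\cO\GL_c\,\gamma_c)\cdot\cO G'.$$
The two bracketed factors are Gelfand--Graev modules of the Levi subgroup of $\GL_c$. They are therefore generated over $\GL(Y)$ by vectors fixed by the Whittaker idempotent $\gamma^Y$. Moving an element of $\GL(Y)$ across $z$ turns it into an element of $\GL(Y')\subset G'$, which commutes with $\GL_c$. Hence we may insert $\gamma^{Y'}e_{U'}$ on both sides. Finally $e_c\gamma^{Y'}e_{U'}=e_{(c,r)}$.
\end{proof}

\begin{proposition}\label{prop:main}
We have $e_c\cU e_c=\cZ_c\cdot\cO G'+\sum_{m>c}e_c\,\cU e_m\,\cU e_c$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:onto} and \ref{lem:cosets} it suffices to consider $\phi(a)$ for $a\in\bS(\kappa,\kappa)$ and $\kappa=(c,r)$. Apply Proposition \ref{prop:span}. The terms with $s\geqslant1$ map into $\cU e_{c+s}\cU$. The other terms are sums of elements $p_1p_2y_\kappa$, with $p_1$ symmetric in $X_1,\dots,X_c$ and $p_2$ symmetric in $X_{c+1},\dots,X_{c+r}$.

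Let primes denote the same constructions for $G'$. Then $u_\kappa=u_cu'_r$, and $X_{c+j}$ acts on this element as $Q^{-c}X'_j$. By \eqref{eq:phi} for $G'$, there is $\xi'\in e'_r\cO G'e'_r$ with $\xi'u'_r=u'_r\,p_2(Q^{-c}X')$. Therefore $\phi(p_1p_2y_\kappa)=\phi(p_1y_c)\,\xi'$, which lies in $\cZ_c\cdot\cO G'$.
\end{proof}

\begin{theorem}\label{thm:der}\hfill
\begin{itemize}
\item[(a)] Let $D$ be a simple unipotent $\kk G$-module, and let $c$ be maximal with $e_cD\neq0$. Then $e_cD$ is a simple $\kk G^{(c)}$-module.
\item[(b)] Let $\chi$ be a unipotent character of $G$, and let $c$ be maximal with $e_c\chi\neq0$. Then $e_c\chi$ is irreducible. The map $D\mapsto e_cD$ is a bijection from the composition factors of $\chi$ not killed by $e_c$ to the composition factors of $e_c\chi$, and $d(\chi,D)=d(e_c\chi,e_cD)$.
\end{itemize}
\end{theorem}

\begin{proof}
The module $e_cD$ is absolutely simple over $e_c\cU e_c$. By Proposition \ref{prop:main}, this algebra acts on it through $\cZ_c\cdot\cO G'$. The image of $\cZ_c$ is central, so it consists of scalars. This proves (a), and in the same way $e_c\chi$ is irreducible.

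Let $M$ be a lattice affording $\chi$. Then $\cZ_c$ acts on $e_cM$ by scalars in $\cO$. So $e_c\cO Ge_c$ and $\cO G'$ have the same image in $\End(e_cM)$. The exact functor $e_c$ sends the simple modules which it does not kill to pairwise non-isomorphic simple $e_c\kk Ge_c$-modules. Part (b) follows.
\end{proof}

\section{Column removal}\label{sec:col}

We return to $G_n=\GU_n(q)$. We write $\lambda+(j^c)$ for the partition obtained by adding $j$ to each of the first $c$ parts of $\lambda$, and $(a,\lambda)$ for the one obtained by adding a first row of length $a$.

\subsection{Two columns}

\begin{proposition}\label{prop:two}
If $\lambda,\mu$ have at most $c$ rows, then $d_{\lambda+(2^c),\mu+(2^c)}=d_{\lambda\mu}$.
\end{proposition}

\begin{proof}
A torus of type $\rho$ in $\GL_m(q^2)$ has type $2\rho$ in the unitary group. Hence $e_m\ch(f)=\ch(s_{1^m}[p_2]^\perp f)$. Let $\nu$ have at most $c$ rows, and compute in $c$ variables. There $s_{1^m}[p_2]$ vanishes for $m>c$, and is the square of the product of the variables for $m=c$. So $e_m\chi_\nu=0$ for $m>c$. Also $e_c\chi_\nu=\chi_\lambda$ if $\nu$ has the form $\lambda^+:=\lambda+(2^c)$, and $e_c\chi_\nu=0$ otherwise.

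The composition factors of $\chi_{\lambda^+}$ have at most $c$ rows, so $e_c$ kills those which are not of the form $D_{\mu^+}$. By Theorem \ref{thm:der}(b), $D_\lambda=e_cD_{\mu^+}$ for some $\mu\geqslant\lambda$. Then $D_\lambda$ occurs in $e_c\chi_{\mu^+}=\chi_\mu$, which forces $\mu=\lambda$. Thus $e_cD_{\lambda^+}=D_\lambda$ for every $\lambda$, and the claim follows by exactness.
\end{proof}

\subsection{A long first row}
The next proof is the usual stable range argument for the Howe correspondence \cite{GuH,GLT}, read over $\cO$.

\begin{lemma}\label{lem:long}
If $\lambda,\mu\vdash m$ and $a\geqslant m$, then $d_{(a,\lambda),(a,\mu)}=d_{\lambda\mu}$.
\end{lemma}

\begin{proof}
We may assume $m>0$. Put $n=a+m$. By \eqref{eq:II}, the multiplicity space of $\chi_\lambda$ in $\Omega_{n,m}$ has character $\sum_j\pm\ch(s_{a+j}\,s_j^\perp s_\lambda)$. By Pieri's rule, this is $\chi_{(a,\lambda)}$ plus unipotent characters whose first row is longer than $a$.

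Let $Z\subset U_m\subset G_n$ be the subgroup acting trivially on $Y_m^\perp$. Its characters correspond to the hermitian forms on $Y_m$. Let $e$ be the idempotent of a nondegenerate form. For a hermitian space $W$ of dimension $m'$, the mixed model \cite{Ge} gives
$$\Omega_{n,m'}=\bigoplus_{\iota\in\Hom(Y_m,W)}\Omega_\iota .$$
The summands have rank $q^{m'(n-2m)}$, are stable under $U_m$, and are permuted by $\GL_m\times G_{m'}$. The group $Z$ acts on $\Omega_\iota$ through the form pulled back by $\iota$. Hence $e\Omega_{n,m'}=0$ for $m'<m$. If $\nu_1>a$, then $\chi_\nu$ occurs in $\Omega_{n,n-\nu_1}$ by the first paragraph. So $e$ kills $\chi_\nu$ and $D_\nu$.

For $m'=m$, the module $e\Omega_{n,m}$ is the sum of the $\Omega_\iota$ over the isometries $\iota$. These are permuted simply transitively by $G_m$, and also by the stabilizer of $e$ in $\GL_m$. Each $\Omega_\iota$ is the irreducible Heisenberg module of the $p$-group $U_m$ over $e$. Therefore $e\Omega_{n,m}\simeq\Omega_\iota\otimes\cO G_m$, and $e\cO G_ne$ maps onto its endomorphism ring over $G_m$.

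It follows that the functor $e\Omega_{n,m}\otimes_{G_m}-$ is exact and sends the simple modules to pairwise non-isomorphic simple modules. It sends $\chi_\lambda$ to $e\chi_{(a,\lambda)}$. So it sends $D_\mu$ to $eD_{(a,\pi(\mu))}$, where $\pi$ is injective and $\pi(\mu)\geqslant\mu$. Such a map on a finite poset is the identity.
\end{proof}

\subsection{One column}
In characteristic zero, Liu and Wang \cite{LW} showed that the first descent deletes the first column. We use a variant of their functor.

\begin{lemma}\label{lem:ineq}
If $4\mid c$ and $\lambda,\mu$ have at most $c$ rows, then $d_{\lambda+(1^c),\mu+(1^c)}\leqslant d_{\lambda\mu}$.
\end{lemma}

\begin{proof}
Put $r=c/2$ and $n=|\lambda|+c$. Since $q^4-1$ is not a prime power and $r$ is even, $\GL_r(q^2)$ contains a semisimple $\ell'$-element without eigenvalue $1$. Let $\beta\in\cO\GL_r(q^2)$ be the central idempotent attached to it in \cite{BM}. Define an exact functor from $G_n$-modules to $G_{n-c}$-modules by
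$$\Desc(M)=\beta e_r(\Omega_n\otimes M).$$
Let $\eta$ be the character of $G_c$ obtained from $\beta\Gamma_r$ by Harish-Chandra induction. The semisimple labels of its constituents have no eigenvalue $1$. Let $\nu\vdash n$ have at most $c$ rows, and let $\psi\in\operatorname{Irr}G_{n-c}$. By \eqref{eq:I},
$$\langle\Desc\chi_\nu,\psi\rangle=\pm\sum_{k\leqslant c}\big\langle\widetilde\Gamma_k\circ\ch(s_{1^k}^\perp s_\nu),\ \eta\circ\psi\big\rangle .$$
The eigenvalue $1$ has multiplicity at least $n-k$ in the labels on the left, and at most $n-c$ on the right. So only $k=c$ contributes, and only when $\psi$ is unipotent. By the orthogonality of Deligne--Lusztig characters, that term is
$$\pm\langle\widetilde\Gamma_c,\eta\rangle\,\langle\ch(s_{1^c}^\perp s_\nu),\psi\rangle,\qquad\text{with}\quad|\langle\widetilde\Gamma_c,\eta\rangle|=\langle\Gamma_r,\beta\Gamma_r\rangle=:N>0 .$$
Write $\hat\lambda=\lambda+(1^c)$. We have shown that $\Desc\chi_{\hat\lambda}=N\chi_\lambda$, and that $\Desc$ kills the characters with fewer than $c$ rows. Hence
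$$N[\chi_\lambda]=\sum_{\mu\geqslant\lambda}d_{\hat\lambda\hat\mu}\,[\Desc D_{\hat\mu}]$$
in the Grothendieck group over $\kk$. By unitriangularity, $D_\mu$ occurs exactly $N$ times in $\Desc D_{\hat\mu}$. Comparing multiplicities of $D_\mu$ gives the inequality.
\end{proof}

\begin{theorem}\label{thm:col}
Let $\ell\nmid q$, and let $\lambda,\mu$ be partitions of the same integer with at most $c$ rows. Then $d_{\lambda+(1^c),\mu+(1^c)}=d_{\lambda\mu}$.
\end{theorem}

\begin{proof}
If $4\mid c$, then Lemma \ref{lem:ineq} and Proposition \ref{prop:two} give
$$d_{\lambda\mu}\geqslant d_{\lambda+(1^c),\mu+(1^c)}\geqslant d_{\lambda+(2^c),\mu+(2^c)}=d_{\lambda\mu}.$$
In general $(a,\lambda)+(1^{c+1})=(a+1,\lambda+(1^c))$. Taking $a$ large and using Lemma \ref{lem:long} twice, we see that the theorem for $c+1$ implies it for $c$.
\end{proof}

\section{Row removal}\label{sec:row}

By Lemma \ref{lem:long}, it remains to show that $d_{(a,\lambda),(a,\mu)}$ does not depend on $a$. The Brauer characters of the $D_\mu$ are rational, so their projective covers $P(\mu)$ are defined over $\mathbb Z_\ell$. We work over this ring.

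\subsection{Soergel bimodules and their trace}
Let $\nu$ be a composition of $N$, and $G_\nu=\prod_iG_{\nu_i}$. Put $\cR=\mathbb Z_\ell[[x_1,\dots,x_N]]$. Let $\cS_\nu$ be the category of Soergel bimodules for $\fS_\nu$. It is generated under tensor products, sums and summands by the $B_\sigma=\cR\otimes_{\cR^\sigma}\cR$, for the simple reflections $\sigma\in\fS_\nu$. It is rigid and Krull--Schmidt, and it contains $B_\kappa=\cR\otimes_{\cR^{\fS_\kappa}}\cR$ when $\kappa$ refines $\nu$. We identify its Grothendieck ring with $\mathbb Z\fS_\nu$ by $[B_\sigma]=1-\sigma$. Let $\Phi_\nu$ be the twist of bimodules by the automorphism
$$1+x_i\longmapsto(1+x_{w_\nu(i)})^{-q}.$$

Let $\cS$ be a rigid additive monoidal category with a monoidal autoequivalence $\Phi$. Its \emph{trace} $\cT(\cS,\Phi)$ is the idempotent completion of the following category. It has an object $\tr A$ for each $A\in\cS$. The morphisms $\tr A\to\tr B$ are spanned by the pairs $(X,g)$ with $X\in\cS$ and $g:XA\to B\Phi(X)$. These are linear in $g$ and subject to
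$$(X',g\circ(h\otimes1))=(X,(1\otimes\Phi h)\circ g)\qquad\text{for }h:X'\to X,\ g:XA\to B\Phi(X').$$
Composition multiplies the objects $X$.

\begin{theorem}[Eteve]\label{thm:eteve}
The category $\cT(\cS_\nu,\Phi_\nu)$ is equivalent to the category of finitely generated projective modules in the unipotent blocks of $\mathbb Z_\ell G_\nu$. If $[A]=\sum_wa_ww$, then the unipotent part of the character of $\tr A$ is $\sum_wa_wR_{\mathsf T(w)}(1)$, where $\mathsf T(w)$ has the cycle type of $ww_\nu$.\qed
\end{theorem}

This is the degree zero form of the following results. The derived category of the unipotent blocks is the categorical trace of Frobenius on the free monodromic Hecke category \cite{E1}, see also \cite{Zh}. That category is generated by Soergel bimodules, compatibly with Frobenius \cite{BR}. Both statements are recalled over $\mathbb Z_\ell$ in \cite[\S1.1]{E3}. The objects $\tr A$ are projective generators, with the stated characters \cite{E2}. Morphisms between them are computed by a bar complex, as in \cite{GHW}, whose homology in degree zero is the group defined above.

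Let $\varphi_\lambda$ be the irreducible character of $\fS_N$ labelled by $\lambda$. For $\nu=(N)$ the theorem gives
\begin{equation}\label{eq:mult}
\langle\tr A,\chi_\lambda\rangle=\pm\varphi_\lambda([A]\,w_\nu),
\end{equation}
with a sign which depends only on $\lambda$.

\subsection{Two ideals}
Fix $1\leqslant a\leqslant n$. Write $(\cS,\Phi)$ for $\nu=(n+1)$, and $(\cS',\Phi')$ for $\nu=(n,1)$. Thus $\cS'$ is a full subcategory of $\cS$. Consider the following tensor ideals, closed under summands:
\begin{itemize}
\item $\cJ\subset\cS$, generated by the $B_\kappa$ with $\kappa$ a composition of $n+1$ with at most $a$ parts,
\item $\cI\subset\cS'$, generated by the $B_{(\kappa,1)}$ with $\kappa$ a composition of $n$ with at most $a$ parts.
\end{itemize}
The class $[B_\kappa]$ is the antisymmetrizer of $\fS_\kappa$. So the classes of $\cJ$ and $\cI$ span the ideals of $\mathbb Q\fS_{n+1}$ and $\mathbb Q\fS_n$ attached to the partitions with first row at most $a$. Let $\bar\cS$ be the quotient of $\cS$ by the morphisms which factor through $\cJ$. The functor $\Phi$ descends to it.

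The first lemma plays the role of Proposition \ref{prop:main}.

\begin{lemma}\label{lem:cells}
If $A,A'\in\cI$ and $X\in\cS$, then $AXA'$ is the direct sum of an object of $\cS'$ and an object of $\cJ$.
\end{lemma}

\begin{proof}
The \emph{width} of a permutation is the length of its longest increasing subsequence. The Kazhdan--Lusztig basis elements $C_u$ with $u$ of width at most $a$ span a two-sided ideal, which contains the classes $[B_\kappa]$ for $\kappa$ with at most $a$ parts. The indecomposable bimodule $B_u$ has class $C_u$ plus a nonnegative combination of lower terms.

Let $B_u$ be a summand of $AXA'$, so that $C_u$ occurs in $[A][X][A']$. By the compatibility of cells with parabolic subgroups \cite{G2}, the two permutations obtained from $u$ by deleting the value $n+1$, or the position $n+1$, have width at most $a$. Hence any increasing subsequence of $u$ of length $a+1$ contains both this value and this position. If there is one, then $u(n+1)=n+1$ and $B_u\in\cS'$.

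Otherwise $u$ lies in the two-sided cell of some $w_\kappa$, where $\kappa$ has at most $a$ parts. The category $\cS$ is the completion of the usual one for the permutation realization, and the two-sided $\ell$-cells of a symmetric group are its Kazhdan--Lusztig cells \cite{Je}. So $B_u\in\cJ$.
\end{proof}

\subsection{The Rouquier complex}
Let $\Delta_\sigma=[B_\sigma\to\cR]$, in degrees $0$ and $1$, and put $\Delta=\Delta_{\sigma_n}\cdots\Delta_{\sigma_1}$. This complex is invertible in $K^b(\cS)$. It satisfies $\Delta B_{\sigma_{j+1}}\simeq B_{\sigma_j}\Delta$, and it is quasi-isomorphic to $\cR$ twisted by $w=\sigma_n\cdots\sigma_1$, see \cite{R}. Note that $ww_{(n+1)}=w_{(n,1)}$.

For $X\in\cS'$, the object $\Delta\Phi(X)\Delta^{-1}$ therefore lies in $\cS'$. We can identify it in the derived category of bimodules, in which $\cS'$ embeds fully faithfully. This gives an isomorphism, natural and monoidal in $X$,
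\begin{equation}\label{eq:comm}
\Phi'(X)\,\Delta\simeq\Delta\,\Phi(X).
\end{equation}
The next lemma is a special case of the Rickard complexes of \cite{CR}.

\begin{lemma}\label{lem:rick}
With $k+1$ variables, $B_{(k,1)}\Delta_{\sigma_k}\cdots\Delta_{\sigma_1}$ is homotopy equivalent to a complex of Soergel bimodules $[B_{(k+1)}\to C]$, in degrees $0$ and $1$.
\end{lemma}

\begin{proof}
The ring $\cR^{\fS_k}$ is generated over $\cR^{\fS_{k+1}}$ by $x_{k+1}$. Let it act on the left on $\cR[z]/\prod_{i\geqslant k+1-j}(z-x_i)$, with $x_{k+1}$ acting as $z$. Let $C_j$ be obtained by applying $\cR\otimes_{\cR^{\fS_k}}-$. Thus $C_{-1}=0$, $C_0=B_{(k,1)}$ and $C_k=B_{(k+1)}$. Let $K_j=[C_j\to C_{j-1}]$ be the natural surjection. We show that $K_j\Delta_\sigma\simeq K_{j+1}$ for $\sigma=\sigma_{k-j}$.

The decomposition $\cR[z]=\cR^\sigma[z]\oplus\cR^\sigma[z](z-x_{k+1-j})$ gives
$$C_jB_\sigma=C_{j+1}\oplus C_{j-1},\qquad C_{j-1}B_\sigma=C_{j-1}\oplus C_{j-1}.$$
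In particular the $C_j$ are Soergel bimodules. The differential of $K_jB_\sigma$ is the natural surjection on the first summands and the identity on the second. So $K_jB_\sigma\simeq[C_{j+1}\to C_{j-1}]$. The map from this complex to $K_j$ is the natural surjection in degree $0$ and the identity in degree $1$. Cancelling this identity in the cone leaves $K_{j+1}$.
\end{proof}

\begin{lemma}\label{lem:pure}
For $A\in\cI$, the object $\Psi(A)=A\Delta[a]$ of $K^b(\bar\cS)$ lies in $\bar\cS$.
\end{lemma}

\begin{proof}
By \eqref{eq:comm} we may assume that $A=B_{(\kappa,1)}$. If $\kappa$ has fewer than $a$ parts, then $A=0$ in $\bar\cS$. Otherwise write $\Delta=\Delta_a\cdots\Delta_1$, where $\Delta_i$ has $\kappa_i$ factors and moves the last strand past the $i$-th block. Put $\kappa(i)=(\kappa_1,\dots,\kappa_i,1,\kappa_{i+1},\dots,\kappa_a)$ and
$$E_i=A\Delta_a\cdots\Delta_{i+1}\simeq\Delta_a\cdots\Delta_{i+1}B_{\kappa(i)} .$$
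Since $B_{\kappa(i)}$ is a summand of its square, $E_{i-1}$ is a summand of $E_i\cdot B_{\kappa(i)}\Delta_i$. By Lemma \ref{lem:rick}, the complex $B_{\kappa(i)}\Delta_i$ has two terms. Its term of degree $0$ is attached to a composition with $a$ parts, so it lies in $\cJ$. By descending induction, $E_i$ is concentrated in degree $a-i$ in $K^b(\bar\cS)$.
\end{proof}

\subsection{Lengthening the first row}
Let $\cT_\cI\subset\cT(\cS',\Phi')$ be the full subcategory of summands of the objects $\tr A$ with $A\in\cI$. By \eqref{eq:comm} and Lemma \ref{lem:pure}, there is a functor
$$\Psi:\cT_\cI\longrightarrow\cT(\bar\cS,\Phi),\qquad\tr A\mapsto\tr\Psi(A),\qquad(X,g)\mapsto(X,g\Delta).$$

\begin{lemma}\label{lem:full}
The functor $\Psi$ is full.
\end{lemma}

\begin{proof}
Let $A\in\cI$ and $X=\Phi'^{-1}(A)$. The pair $(X,\mathrm{id})$ is the cyclicity isomorphism $\tr A\to\tr X$. Composing it with its inverse, we represent the identity of $\tr A$ by pairs whose first component lies in $\cI$. The same then holds for $\tr\Psi(A)$.

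Any morphism $\tr\Psi(A)\to\tr\Psi(B)$ is therefore a sum of pairs $(X,g)$ with $X\in\cI\cS\cI$. By Lemma \ref{lem:cells} we may take $X\in\cS'$. By \eqref{eq:comm}, $g$ is then a morphism $XA\Delta\to B\Phi'(X)\Delta$. As $\Delta$ is invertible, it comes from a morphism $XA\to B\Phi'(X)$ in $\bar\cS$. This lifts to the full subcategory $\cS'$ of $\cS$.
\end{proof}

\begin{proposition}\label{prop:len}
If $\lambda,\mu\vdash n-a$ and $\lambda_1,\mu_1\leqslant a$, then $d_{(a+1,\lambda),(a+1,\mu)}=d_{(a,\lambda),(a,\mu)}$.
\end{proposition}

\begin{proof}
If $g$ factors through $J\in\cJ$, then $(X,g)$ factors through $\tr(X^\vee J)$. So $\cT(\bar\cS,\Phi)$ is the quotient of $\cT(\cS,\Phi)$ by the morphisms which factor through $\tr\cJ$. Its indecomposable objects are the nonzero images of the $P(\nu)$, $\nu\vdash n+1$. For $\rho_1>a$, the character $\chi_\rho$ does not occur in $\tr\cJ$, by \eqref{eq:mult}. Hence its multiplicity $m_\rho$ is defined on the quotient, and $m_\rho(P(\nu))=d_{\rho\nu}$.

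Let $A\in\cI$. The class of $\Psi(A)$ is $\pm[A]w$, so
$$m_\rho(\tr\Psi(A))=\pm\varphi_\rho([A]\,w_{(n,1)}).$$
Restrict $\varphi_\rho$ to $\fS_n$. Only the constituents with first row at most $a$ contribute. We find, for $P=\tr A$,
\begin{equation}\label{eq:m}
m_\rho(\Psi P)=\begin{cases}\pm\langle P,\chi_{(a,\lambda)}\boxtimes1\rangle&\text{if }\rho=(a+1,\lambda)\text{ with }\lambda_1\leqslant a,\\0&\text{otherwise,}\end{cases}
\end{equation}
with signs independent of $A$.

The unipotent parts of these $\tr A$ span the same space as the $\chi_\nu\boxtimes1$ with $\nu_1\leqslant a$. By unitriangularity, the indecomposable objects of $\cT_\cI$ are thus exactly the projective covers of the $D_\nu\boxtimes1$ with $\nu_1\leqslant a$. Moreover the classes of the $\tr A$ span the rational Grothendieck group of $\cT_\cI$. So \eqref{eq:m} holds for every $P\in\cT_\cI$. Multiplicities are nonnegative, so the signs may be dropped.

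Take for $P$ the projective cover of $D_{(a,\mu)}\boxtimes1$. By \eqref{eq:m}, $\Psi P$ is nonzero, and the largest $\rho$ with $m_\rho(\Psi P)\neq0$ is $(a+1,\mu)$. By Lemma \ref{lem:full}, the endomorphism ring of $\Psi P$ is a quotient of a local ring. Hence $\Psi P$ is indecomposable, and it is the image of $P((a+1,\mu))$. Now \eqref{eq:m} is the required equality.
\end{proof}

\begin{theorem}\label{thm:row}
Let $\ell\nmid q$, and let $\lambda,\mu$ be partitions of the same integer with $\lambda_1,\mu_1\leqslant a$. Then $d_{(a,\lambda),(a,\mu)}=d_{\lambda\mu}$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:len} we may increase $a$ until $a\geqslant|\lambda|$. Then apply Lemma \ref{lem:long}.
\end{proof}

\begin{remark}
For $\ell>n$, as in \cite{DM}, the groups $\mathrm{SU}_n(q)$ and $\GU_n(q)$ have the same unipotent decomposition matrix. So both rules hold for the special unitary groups. In particular the two entries of \cite[Table 12]{DM} which Dudas and Malle predicted from these rules are correct:
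$$d_{41^6,\,4321}=d_{1^6,\,321}=2,\qquad d_{3^31,\,4321}=d_{2^3,\,321}=0 .$$
\end{remark}

\end{document}
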